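\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Absolute continuity of parabolic measure]{Non-divergence form parabolic equations with measurable coefficients: Absolute continuity of parabolic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H=\sum_{i,j=1}^n a_{ij}(x,t)\p_i\p_j-\p_t$ be uniformly parabolic in a Lipschitz cylinder $\Om_T$. Its parabolic measure is known to be doubling, but it can be singular even when the coefficients are continuous. We assume that near a boundary point the coefficients do not depend on one variable transversal to the boundary. They may depend measurably on the other space variables and on time, and the ellipticity ratio is arbitrary. We prove: 1) the $A_\infty$ property of parabolic measure with respect to surface measure (Theorem \ref{T:par}); 2) the same property for the elliptic measure of a stationary operator, in every dimension (Theorem \ref{T:ell}); 3) a Carleson measure estimate for the oscillation of bounded solutions (Theorem \ref{T:cme}). These are the non-divergence counterparts of theorems of Jerison--Kenig, Hofmann--Kenig--Mayboroda--Pipher and Auscher--Egert--Nystr\"om. The main new tool is an interior estimate: solutions have $1+\kappa$ derivatives in $L^2$, provided that Lebesgue measure is replaced by a positive solution of the adjoint equation.
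\end{abstract}

\maketitle

\section{Introduction}\label{S:i}

Let $\Om\subset\R^n$, $n\ge2$, be a bounded Lipschitz domain with constants $M$, $r_0$, and set $\Om_T=\Om\times(0,T)$. This paper is about the way in which nonnegative solutions of
\begin{equation}\label{Hu}
Hu=Lu-\p_tu=\sum_{i,j=1}^na_{ij}(x,t)\p_i\p_ju-\p_tu=0
\end{equation}
depend on their values on the lateral boundary $S_T=\p\Om\times(0,T)$. The matrix $A=\{a_{ij}\}$ is real and symmetric, and for some $\lambda\ge1$ it satisfies
\begin{equation}\label{ell}
\lambda^{-1}|\xi|^2\le A(x,t)\xi\cdot\xi\le\lambda|\xi|^2,\qquad (x,t)\in\R^{n+1},\ \xi\in\R^n.
\end{equation}

No modulus of continuity of $A$ will be used. Its place is taken by a structural condition at the point $x_0\in\p\Om$ under consideration. We require that, in suitable orthonormal coordinates $x=(x',x_n)$, and for some $\psi:\R^{n-1}\to\R$ with $|\nabla\psi|\le M$,
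\begin{equation}\label{ind}
\begin{gathered}
\Om\cap B(x_0,r_0)=\{x_n>\psi(x')\}\cap B(x_0,r_0),\\
A(x,t)\ \text{does not depend on $x_n$ in } B(x_0,r_0)\times\R .
\end{gathered}
\end{equation}
The condition then also holds, with $r_0/2$, at all boundary points of $B(x_0,r_0/2)$.

For measurable $A$ the Dirichlet problem need not be well posed, see \cite{N}. We therefore take $A$ smooth, and prove estimates which do not depend on its smoothness. Corollary \ref{C:meas} below removes this assumption. For $f\in C(\p_p\Om_T)$, where $\p_p$ denotes the parabolic boundary, the solution of $Hu=0$ with boundary values $f$ is
\[
u(X)=\int_{\p_p\Om_T}f\,d\omega^X,\qquad X=(x,t)\in\Om_T,
\]
and $\omega^X$ is the \emph{parabolic measure}. If $A$ does not depend on $t$, the \emph{elliptic measure} $\omega_L^x$ on $\p\Om$ is defined in the same way. We write
\[
C_r(X)=B(x,r)\times(t-r^2,t+r^2),\qquad \Delta(X,r)=S_T\cap C_r(X),
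\]
and $\delta(x)=\operatorname{dist}(x,\p\Om)$. The letter $\sigma$ stands for surface measure, both on $S_T$ and on $\p\Om$. Our results are the following.

\begin{thrm}[$A_\infty$ property of parabolic measure]\label{T:par}
Assume \eqref{ell} and \eqref{ind}, and let $K\ge1$. There are $c\ge1$ and $p>1$, depending only on $n,\lambda,M,K$, with the following property. Let $X_0=(x_0,t_0)\in S_T$, let $0<cr<\min\{r_0,\sqrt{t_0}\}$, and let $X=(x,t)\in\Om_T$ satisfy $t>t_0$ and
\[
|x-x_0|\le K\sqrt{t-t_0},\qquad cr\le\sqrt{t-t_0}\le Kr_0 .
\]
Put $\Delta=\Delta(X_0,r)$ and $\omega=\omega^X$. Then for every Borel set $E\subset\Delta$,
\begin{equation}\label{Ainf}
\frac1c\Big(\frac{\sigma(E)}{\sigma(\Delta)}\Big)^{c}\le\frac{\omega(E)}{\omega(\Delta)}\le c\Big(\frac{\sigma(E)}{\sigma(\Delta)}\Big)^{1/c}.
\end{equation}
In particular $\omega$ and $\sigma$ are mutually absolutely continuous on $\Delta$. Moreover,
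\begin{equation}\label{RH}
\Big(\frac1{\sigma(\Delta)}\int_\Delta\Big(\frac{d\omega}{d\sigma}\Big)^pd\sigma\Big)^{1/p}\le c\,\frac{\omega(\Delta)}{\sigma(\Delta)} .
\end{equation}
\end{thrm}

\begin{thrm}[$A_\infty$ property of elliptic measure]\label{T:ell}
Assume \eqref{ell} and \eqref{ind}, and let $A$ be independent of $t$. There are $c\ge1$ and $p>1$, depending only on $n,\lambda,M$, such that \eqref{Ainf} and \eqref{RH} hold for $\Delta=\p\Om\cap B(x_0,r)$ and $\omega=\omega_L^x$, whenever $0<cr<r_0$ and $x\in\Om\setminus B(x_0,cr)$.
\end{thrm}

\begin{thrm}[Carleson measure estimate]\label{T:cme}
Assume \eqref{ell} and \eqref{ind}. There is $c=c(n,\lambda,M)$ such that, if $X_0=(x_0,t_0)\in S_T$, $0<cr<\min\{r_0,\sqrt{t_0},\sqrt{T-t_0}\}$, and $u$ solves \eqref{Hu} in $\Om_T\cap C_{cr}(X_0)$ with $|u|\le1$, then
\[
\int_{\Om_T\cap C_r(X_0)}\Big(\osc_{C_{\delta(x)/2}(x,t)}u\Big)^2\,\frac{dx\,dt}{\delta(x)}\le c\,r^{n+1}.
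\]
\end{thrm}

\begin{cor}[Measurable coefficients]\label{C:meas}
Let $A$ be measurable, and let $A^j\to A$ almost everywhere, where the $A^j$ are smooth and satisfy \eqref{ell} and \eqref{ind} with fixed constants. Then every weak limit point of the corresponding parabolic measures $\omega_j^X$ satisfies the conclusions of Theorem \ref{T:par}. The same holds for elliptic measures and Theorem \ref{T:ell}.
\end{cor}

If $A$ itself satisfies \eqref{ell} and \eqref{ind}, its mollifications are admissible in the corollary, after halving $r_0$.

The boundary theory of nonnegative solutions has two parts. The first consists of the backward Harnack inequality, the comparison theorem and the doubling property. For non-divergence operators with measurable coefficients it was developed by Bauman \cite{B} and Garofalo \cite{G}, and completed by Fabes, Safonov and Yuan \cite{FSY}, \cite{SY}. Frentz, Garofalo, G\"otmark, Munive and Nystr\"om \cite{FGGMN} extended it to operators built from H\"ormander vector fields, with H\"older continuous coefficients.

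Doubling does not identify the null sets of $\omega$, and so it does not tell which discontinuous boundary data are admissible. This is the subject of the second part. Absolute continuity is due to Dahlberg \cite{D} for the Laplacian and to Fabes and Salsa \cite{FSa} for the heat equation. For H\"ormander vector fields and domains with an outer ball condition see \cite{CGN}, \cite{GM}. For rough coefficients some hypothesis is needed, because non-divergence operators with continuous coefficients can have singular elliptic or parabolic measure, see \cite{MMS}, \cite{FK}.

In divergence form two kinds of hypothesis are known to suffice. One is a Carleson condition on the coefficients \cite{FKP}, \cite{KP}. It has been carried over to non-divergence form, see \cite{R}, \cite{DW}. The other is the transversal independence \eqref{ind}. It was treated by Jerison and Kenig \cite{JK} for symmetric matrices, by Kenig, Koch, Pipher and Toro \cite{KKPT} for non-symmetric matrices in the plane, by Hofmann, Kenig, Mayboroda and Pipher \cite{HKMP} in all dimensions, and by Auscher, Egert and Nystr\"om \cite{AEN} for parabolic equations.

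As far as we know, the non-divergence analogue of these theorems was open, also for stationary equations in a half-space. The exceptions are the cases in which the variables separate, or in which the equation can be put in divergence form. The latter happens if $\{a_{ij}\}_{i,j<n}$ is constant, and for stationary equations in the plane. The proofs in \cite{HKMP} and \cite{AEN} rest on the solution of the Kato square root problem. Its non-divergence version, due to Escauriaza, Hidalgo-Palencia and Hofmann \cite{EHH}, assumes that the global adjoint solution is an $A_2$ weight. We need neither this assumption nor a square root estimate. Our results concern the commuting case of the operators in \cite{FGGMN}, and we make no claim for general vector fields.

We now describe the proof. Following Escauriaza and Kenig \cite{EK}, we integrate against a positive solution $W$ of the adjoint equation. By \eqref{ind} it can be taken independent of $x_n$. In a half-space, the bound for $\int x_n|\nabla u|^2W$ then reduces to a bound for the integrals
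\[
\int\p_j(u^2)\,a_{jn}W\,dx\,dt,\qquad j<n.
\]
These do not converge absolutely, and $a_{jn}W$ has no smoothness. However, $a_{jn}W$ is a difference of two $A_\infty$ weights, so its increments from one scale to the next are square summable. To use this we need some regularity of $\nabla u$ in $L^2(W)$. We obtain it in Lemma \ref{L:diff}, by interpolating between the second derivative estimate of Lin and Wang \cite{L}, \cite{W} and a new weighted estimate of Meyers type. The latter comes from a Poincar\'e inequality for solutions, Lemma \ref{L:poin}, which holds although $W$ need not be an $A_2$ weight. The integrations by parts in the transversal variable are in the spirit of \cite{KP}. The passage from Theorem \ref{T:cme} to Theorem \ref{T:par} adapts the argument of Kenig, Kirchheim, Pipher and Toro \cite{KKiPT}, see also \cite{DPP}, with random signs as in \cite{GMT}.

Section \ref{S:prelim} collects the known results that we use. Section \ref{S:basic} contains the weighted interior estimates. Theorem \ref{T:cme} is proved in Section \ref{S:cme}, and Theorems \ref{T:par} and \ref{T:ell} and Corollary \ref{C:meas} in Section \ref{S:main}.

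\section{Preliminaries}\label{S:prelim}

\subsection{Notation}

We write $f\lesssim g$ if $f\le cg$ with $c=c(n,\lambda,M)$, and $f\approx g$ if also $g\lesssim f$. The symbol $\nabla$ is the gradient in the space variables. For $X=(x,t)$ and $Y=(y,\tau)$ let
\[
d(X,Y)=\max\{|x_1-y_1|,\dots,|x_n-y_n|,|t-\tau|^{1/2}\}.
\]
The open balls of this metric are denoted by $Q_r(X)$, and $Q_r=Q_r(0)$. For smooth $F$ the first order Taylor remainder is
\[
\cR_XF(Y)=F(Y)-F(X)-\nabla F(X)\cdot(y-x).
\]

We put $z=(x',t)\in\R^{n-1}\times\R$. The analogous metric in this space is also called $d$, and its balls are $I_r(z)$. A \emph{cube} $R$ of side $\ell(R)=\ell$ is a translate of $[0,\ell)^{n-1}\times[0,\ell^2)$, and $aR$ is its parabolic dilate about the center. Each cube splits into $2^{n+1}$ children of side $\ell/2$, and generates a dyadic grid. Sums over $R\subset R_0$ run over the dyadic descendants of $R_0$, including $R_0$.

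\subsection{The maximum principle and interior estimates}

\begin{thrm}\label{T:int}
There are $\alpha,\eps_0\in(0,1)$, depending only on $n,\lambda$, such that the following statements hold.

\emph{(a)} Let $D\subset Q_\rho$ be a cylinder, let $b$ be measurable with $|b|\le\Lambda$, and let $w$ be smooth in $\overline D$ with $Hw+b\cdot\nabla w\ge-f$. Then
\[
\sup_Dw\le\sup_{\p_pD}w+c(n,\lambda,\Lambda,\rho)\|f\|_{L^{n+1}(D)}.
\]

\emph{(b)} If $Hu=0$ in $Q_2$, then $|u(X)-u(Y)|\lesssim d(X,Y)^\alpha\osc_{Q_2}u$ for $X,Y\in Q_{7/4}$.

\emph{(c)} Let $Hu=0$ and $|u|\le1$ in $Q_8$. For $X=(x,t)\in Q_1$ let $\Theta(X)$ be the supremum of $|\cR_Xu(Y)|/d(X,Y)^2$ over the points $Y=(y,\tau)\in\overline{Q_1(X)}\setminus\{X\}$ with $\tau\le t$. Then $|\{X\in Q_1:\Theta(X)>\Lambda\}|\lesssim\Lambda^{-\eps_0}$ for all $\Lambda>0$.
\end{thrm}

Part (a) is Krylov's maximum principle \cite{Kr}, \cite{Ts}, and (b) is due to Krylov and Safonov \cite{KS}. Part (c) is the parabolic $W^{2,\eps}$ estimate of \cite{W}, see also \cite{Dn}, applied to $u$ and $-u$.

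We also use the Harnack inequality of \cite{KS} along chains. Let $u\ge0$ solve \eqref{Hu} in $\Om_T$, and let $\rho<\eps r_0$. If $(y_1,\tau_1),(y_2,\tau_2)\in\Om_T$ satisfy $\delta(y_i)\ge\eps\rho$, $|y_1-y_2|\le\rho/\eps$, $\tau_1\ge\eps\rho^2$ and $\eps\rho^2\le\tau_2-\tau_1\le\rho^2/\eps$, then $u(y_1,\tau_1)\le c(n,\lambda,M,\eps)\,u(y_2,\tau_2)$.

\subsection{Parabolic measure}

For $y\in\p\Om$ and $\rho<r_0$ fix a point $y_\rho\in\Om\cap B(y,\rho)$ with $\delta(y_\rho)\gtrsim\rho$. For $Y=(y,\tau)\in S_T$ put $Y_\rho^\pm=(y_\rho,\tau\pm2\rho^2)$. The next theorem is from \cite{FSY} and \cite{SY}, and does not use \eqref{ind}. Its three parts correspond to Lemma 5.1, Lemma 4.1 and Theorem 1.3 of \cite{FGGMN}.

\begin{thrm}\label{T:FSY}
There are $c,k\ge1$, depending only on $n,\lambda,M$, such that the following holds for $Y=(y,\tau)\in S_T$ and $c\rho<\min\{r_0,\sqrt\tau,\sqrt{T-\tau}\}$.

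\emph{(a)} $\omega^X(\Delta(Y,2\rho))\ge1/c$ for $X\in\Om_T\cap C_\rho(Y)$.

\emph{(b)} If $u,v\ge0$ solve \eqref{Hu} in $\Om_T$ and $v$ vanishes continuously on $\Delta(Y,2k\rho)$, then
\[
u(Y^-_{k\rho})\,v\le c\,v(Y^+_{k\rho})\,u\qquad\text{in }\Om_T\cap C_\rho(Y)\cap\{t<\tau\}.
\]

\emph{(c)} If $X=(x,t)\in\Om_T$, $|x-y|\le K\sqrt{t-\tau}$ and $4\rho\le\sqrt{t-\tau}\le Kr_0$, then $\omega^X(\Delta(Y,2\rho))\le c(n,\lambda,M,K)\,\omega^X(\Delta(Y,\rho))$.
\end{thrm}

We need the following standard consequence.

\begin{lemma}\label{L:pole}
Let $Y,\rho$ be as in Theorem \ref{T:FSY}, with a larger $c$. Let $X\in\Om_T$ satisfy $|x-y|\le K\sqrt{t-\tau}$ and $20\rho\le\sqrt{t-\tau}\le Kr_0$. Then for every Borel set $F\subset\Delta(Y,\rho)$,
\[
\omega^{Y_\rho^+}(F)\,\omega^X(\Delta(Y,\rho))\le c(n,\lambda,M,K)\,\omega^X(F).
\]
If $A$ is independent of $t$, $F\subset\Delta=\p\Om\cap B(y,\rho)$ and $x\in\Om\setminus B(y,2\rho)$, then $\omega_L^{y_\rho}(F)\,\omega_L^x(\Delta)\lesssim\omega_L^x(F)$.
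\end{lemma}

\begin{proof}
Let $Y'=(y,\tau+10\rho^2)$, $u(Z)=\omega^Z(F)$, $v(Z)=\omega^Z(\Delta(Y',\rho))$ and $a=u(Y_\rho^+)$. We claim that $av\lesssim u$ on $\Om_T\cap\p C_{2\rho}(Y')$. Fix a small $\eps=\eps(n,\lambda,M)$. At the points with $\delta\ge\eps\rho$ the claim follows from $v\le1$ and the Harnack inequality. Any other point lies in $C_{2\eps\rho}(Z')$, at a time earlier than that of $Z'$, for some $Z'\in S_T$ such that $v$ vanishes on $\Delta(Z',4k\eps\rho)$. The point $(Z')^-_{2k\eps\rho}$ has time at least $\tau+5\rho^2$, so $u\gtrsim a$ there. The claim now follows from Theorem \ref{T:FSY}(b).

By the maximum principle, $av\lesssim u$ in $\Om_T\setminus C_{2\rho}(Y')$, and in particular at $X$. Finally, $\Delta(Y,\rho)\subset\Delta(Y',4\rho)$, and Theorem \ref{T:FSY}(c) gives $\omega^X(\Delta(Y',4\rho))\le c\,v(X)$.

In the stationary case apply the same argument on $\Om\cap\p B(y,2\rho)$ to the time independent solutions $\omega_L^{\,\cdot}(F)$ and $\omega_L^{\,\cdot}(\Delta)$, and use the elliptic maximum principle.
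\end{proof}

\subsection{Weights and adjoint solutions}\label{SS:W}

We recall the theorem of Coifman and Fefferman \cite{CF}, whose proof applies to parabolic cubes as well as to Euclidean ones.

\begin{thrm}\label{T:CF}
Let $\nu$ be a finite nonzero measure on a cube $R_0$, such that each dyadic subcube carries a fixed fraction of the mass of its parent. The following are quantitatively equivalent.

\emph{(i)} There are $\theta,\eps\in(0,1)$ such that $\nu(E)\ge\eps\,\nu(R)$ for all dyadic $R\subset R_0$ and all Borel $E\subset R$ with $|E|\ge\theta|R|$.

\emph{(ii)} $d\nu=k\,dz$, and $k$ satisfies a reverse H\"older inequality on the dyadic $R\subset R_0$.

In this case $1/k$ satisfies a reverse H\"older inequality with respect to $\nu$, and each of the ratios $\nu(E)/\nu(R)$, $|E|/|R|$ is bounded by a constant times a positive power of the other.
\end{thrm}

Theorem \ref{T:cme} involves $A$ only in a bounded set on which it does not depend on $x_n$. In the rest of this section, and in Sections \ref{S:basic} and \ref{S:cme}, we may therefore assume that $A=A(z)$ is smooth and periodic in all the variables $z=(x',t)$. For a weight $W$ we write $W(E)=\int_EW$.

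The next lemma is due to Escauriaza \cite{E}; for the elliptic case see \cite{B}, \cite{FSt}. We include a short proof, in which the scale is selected as in \cite{FSY}.

\begin{lemma}\label{L:W}
There is a smooth function $W=W(z)>0$ with $\sum_{i,j<n}\p_i\p_j(a_{ij}W)+\p_tW=0$, such that for all $z$ and $r$,
\[
W(I_{2r}(z))\lesssim W(I_r(z)),\qquad \Big(\frac1{|I_r|}\int_{I_r(z)}W^{\frac n{n-1}}\Big)^{\frac{n-1}n}\lesssim\frac{W(I_r(z))}{|I_r|}.
\]
\end{lemma}

\begin{proof}
The period map of the adjoint equation on the torus is compact and strongly positive, and it preserves the integral. The Krein--Rutman theorem gives a positive periodic solution $W$. If $g=g(z)$ decays rapidly in $x'$, then
\begin{equation}\label{dual}
\frac d{dt}\int gW\,dx'=-\int(Hg)W\,dx'.
\end{equation}

Fix $(x_0',t_0)$ and $r$, and let $w(\rho,t)=\int_{|x'-x_0'|<\rho}W(x',t)\,dx'$. Let $g$ solve $Hg=0$ after time $t$, with an initial datum which has values in $[0,1]$, equals $1$ on $B(x_0',\rho/2)$ and vanishes outside $B(x_0',\rho)$. By a barrier and the Harnack inequality, $g\ge1/c(k)$ on $B(x_0',k\rho)$ at time $t+\rho^2$. Hence \eqref{dual} gives
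\begin{equation}\label{fwd}
w(k\rho,t+\rho^2)\le c(k)\,w(\rho,t),\qquad k\ge1.
\end{equation}
Iterating with $k=2$ we find $\gamma=\gamma(n,\lambda)\ge n$ such that $w(\rho,t_\rho)\le(\rho/r)^\gamma w(r,t_0)$ for $\rho=2^jr$, where $t_\rho=t_0+(\rho^2-r^2)/3$.

Put $w^*(\rho)=\sup_{|t-t_0|\le4\rho^2}w(\rho,t)$. Since $W$ is bounded, $\rho^{-\gamma}w^*(\rho)$ attains its maximum over $\rho=2^jr$, $j\ge1$. Fix a maximizer $\rho$, and let $g=\exp(-(1+|x'-x_0'|^2/\rho^2)^{1/2})$. As $|Hg|\lesssim\rho^{-2}g$, \eqref{dual} shows that $\int gW\,dx'\gtrsim w^*(\rho)$ at every time with $|t-t_0|\le4\rho^2$. At these times $w(2^j\rho,t)\le2^{j\gamma}w^*(\rho)$. So for a large $k=k(n,\lambda)$ the set $\{|x'-x_0'|>k\rho\}$ contributes less than half of the integral. By \eqref{fwd},
\[
w^*(\rho)\lesssim w(k\rho,t_\rho+\rho^2)\lesssim w(\rho,t_\rho)\le(\rho/r)^\gamma w(r,t_0).
\]
By the choice of $\rho$ we conclude that
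\begin{equation}\label{slice}
w^*(2r)\le(2r/\rho)^\gamma w^*(\rho)\lesssim w(r,t_0).
\end{equation}
This implies the doubling property.

For the second inequality we may take $I_r(z)=I_1(0)$. Given $0\le f\in C_0^\infty(I_1(0))$, let $g$ solve $Hg=-f$ with $g=0$ at $t=-1$, and let $G=\sup_{t\le1}g$. An exponential barrier gives $g\lesssim Ge^{-|x'|}$ for $t\le1$. Theorem \ref{T:int}(a), in $n-1$ space variables and in a cylinder of large fixed radius, then gives $G\le c\|f\|_{L^n}+G/2$. By \eqref{dual} and \eqref{slice},
\[
\int fW\,dz=\int(gW)(x',1)\,dx'\lesssim\|f\|_{L^n}\int e^{-|x'|}W(x',1)\,dx'\lesssim\|f\|_{L^n}W(I_1(0)).
\]
The assertion follows by duality.
\end{proof}

We also regard $W$ as a function on $\R^{n+1}$ which is independent of $x_n$. Then
\begin{equation}\label{adj}
\int(Hg)\,W\,dx\,dt=0,\qquad g\in C_0^\infty(\R^{n+1}).
\end{equation}
The measure $W\,dx\,dt$ is doubling on the sets $Q_r(X)$. By Theorem \ref{T:CF}, for $E\subset Q=Q_r(X)$ each of the ratios $W(E)/W(Q)$, $|E|/|Q|$ is bounded by a constant times a power of the other.

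\begin{lemma}\label{L:transfer}
Let $\nu_1,\nu_2$ be the measures $dz$ and $W\,dz$, in either order. If $c_R\ge0$ and $\sum_{R\subset P}c_R\,\nu_1(R)\le\nu_1(P)$ for all dyadic $P\subset R_0$, then $\sum_{R\subset R_0}c_R\,\nu_2(R)\lesssim\nu_2(R_0)$.
\end{lemma}

\begin{proof}
Let $f=\sum_{R\subset R_0}c_R1_R$. Expanding $f^k$ and ordering the cubes by inclusion, we get $\int f^kd\nu_1\le k!\,\nu_1(R_0)$ for every integer $k\ge1$. Now estimate $\int f\,d\nu_2$ by H\"older's inequality and the reverse H\"older inequality for $d\nu_2/d\nu_1$.
\end{proof}

\section{Basic estimates}\label{S:basic}

In this section $\langle f\rangle_E=W(E)^{-1}\int_EfW$, and all solutions are bounded. The statements are invariant under translations and parabolic dilations.

\begin{lemma}\label{L:cacc}
If $Hu=0$ in $Q_{2r}$, then $\langle|\nabla u|^2\rangle_{Q_r}^{1/2}\lesssim r^{-1}\osc_{Q_{2r}}u$.
\end{lemma}

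\begin{proof}
We may assume $r=1$ and $|u|\le\osc_{Q_2}u=1$. Let $\chi\in C_0^\infty(Q_2)$ equal $1$ on $Q_1$. By \eqref{adj},
\[
0=\int H(u^2\chi^2)W=\int\big(2\chi^2A\nabla u\cdot\nabla u+8u\chi A\nabla u\cdot\nabla\chi+u^2H(\chi^2)\big)W.
\]
The result follows from Young's inequality and doubling.
\end{proof}

The next lemma says that a solution cannot do all of its oscillation on a small set. The reason is that where the gradient is small we can add a large drift to the equation at little cost.

\begin{lemma}\label{L:small}
For every $\vartheta\in(0,1)$ there is $\eta=\eta(n,\lambda,\vartheta)>0$ with the following property. Let $Hu=0$ in $Q_2$ and $\osc_{Q_2}u\le1$. If the set $E=\{X\in Q_2:|\nabla u(X)|>\eta\}$ has $|E|\le\eta$, then $\osc_{Q_1}u\le10\vartheta$.
\end{lemma}

\begin{proof}
We may assume $u(0,-2)=0$. Fix $X_1=(x_1,t_1)\in Q_1$, and let
\[
D=(-\tfrac32,\tfrac32)^n\times(-2,t_1),\qquad\gamma(t)=\frac{t+2}{t_1+2}\,x_1,
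\]
\[
\phi(x,t)=N|x-\gamma(t)|^4+\vartheta(t+2).
\]
On the lateral boundary of $D$ we have $|x-\gamma(t)|\ge1/2$. On the bottom, $|u|\lesssim|x|^\alpha$ by Theorem \ref{T:int}(b). So we can fix $N=N(n,\lambda,\vartheta)$ such that $u-\phi\le\vartheta$ on $\p_pD$.

In $D$ we have $H\phi\le cN|x-\gamma(t)|^2-\vartheta$ and $|\nabla\phi|=4N|x-\gamma(t)|^3$. Thus $|\nabla\phi|$ is bounded from below wherever $H\phi>0$, and there is $\Lambda=\Lambda(n,\lambda,\vartheta)$ such that $H\phi\le\Lambda|\nabla\phi|$ in $D$. Let $b=-\Lambda\nabla\phi/|\nabla\phi|$ at the points outside $E$ where $\nabla\phi\ne0$, and $b=0$ elsewhere. Then
\[
H(u-\phi)+b\cdot\nabla(u-\phi)=b\cdot\nabla u-\big(H\phi-\Lambda1_{E^c}|\nabla\phi|\big)\ge-\Lambda\eta-cN1_E .
\]
By Theorem \ref{T:int}(a),
\[
u(X_1)-\phi(X_1)\le\vartheta+c(n,\lambda,\vartheta)\big(\eta+\eta^{1/(n+1)}\big)\le2\vartheta
\]
if $\eta$ is small. Since $\phi(X_1)\le3\vartheta$, we get $u(X_1)\le5\vartheta$. The same applies to $-u$.
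\end{proof}

\begin{lemma}\label{L:poin}
If $Hu=0$ in $Q_{2r}$, then $\osc_{Q_r}u\lesssim r\,\langle|\nabla u|\rangle_{Q_{2r}}$.
\end{lemma}

\begin{proof}
Suppose first that $r=1$ and $\osc_{Q_2}u=1$. If $\langle|\nabla u|\rangle_{Q_2}$ is small enough, depending on $\vartheta$, then the set $E$ of Lemma \ref{L:small} has small $W$-measure relative to $Q_2$, and hence $|E|\le\eta$. By homogeneity and scaling, for every $\vartheta\in(0,1)$ and every solution in $Q_{2\rho}(Y)$,
\begin{equation}\label{pre}
\osc_{Q_\rho(Y)}u\le10\vartheta\osc_{Q_{2\rho}(Y)}u+c(\vartheta)\,\rho\,\langle|\nabla u|\rangle_{Q_{2\rho}(Y)}.
\end{equation}

It remains to absorb the first term. Let $r=1$ and $a=\langle|\nabla u|\rangle_{Q_2}$. By doubling there is $\gamma>0$ such that $\langle|\nabla u|\rangle_{Q_\rho(Y)}\lesssim\rho^{-\gamma}a$ whenever $Q_\rho(Y)\subset Q_2$. Put
\[
S=\sup\Big\{\rho^\gamma\osc_{Q_\rho(X)}u\ :\ Q_{2\rho}(X)\subset Q_2\Big\}<\infty .
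\]
Such a set $Q_\rho(X)$ is connected, and it is covered by $c(n)$ sets $Q_{\rho/4}(Y)$ with $Y\in Q_\rho(X)$. For these $Y$ we have $Q_\rho(Y)\subset Q_2$, so $Q_{\rho/2}(Y)$ is admissible in the definition of $S$. Applying \eqref{pre} to each $Q_{\rho/4}(Y)$ and adding, we get $S\le10c(n)2^\gamma\vartheta S+c(\vartheta)a$. For small $\vartheta$ this gives $S\lesssim a$.
\end{proof}

We come to the main interior estimate.

\begin{lemma}\label{L:diff}
There is $\kappa=\kappa(n,\lambda)\in(0,\alpha]$ with the following property. Let $Hu=0$ in $Q_{16}$, and for $X\in Q_1$ put
\[
N(X)=|\nabla u(X)|+\sup_{Y\in Q_1(X)\setminus\{X\}}\frac{|\cR_Xu(Y)|}{d(X,Y)^{1+\kappa}}.
\]
Then $\langle N^2\rangle_{Q_1}^{1/2}\lesssim\osc_{Q_{16}}u$.
\end{lemma}

\begin{proof}
We may assume $|u|\le\osc_{Q_{16}}u=1$. By Lemmas \ref{L:cacc} and \ref{L:poin},
\[
\langle|\nabla u|^2\rangle_{Q_\rho(Y)}^{1/2}\lesssim\langle|\nabla u|\rangle_{Q_{4\rho}(Y)}\qquad\text{whenever }Q_{4\rho}(Y)\subset Q_8 .
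\]
Gehring's lemma for doubling measures (see \cite{Z} or \cite[Theorem 3.22]{BB}) improves such an inequality to an exponent $q=q(n,\lambda)>2$. Thus
\[
\langle|\nabla u|^q\rangle_{Q_4}^{1/q}\lesssim\langle|\nabla u|^2\rangle_{Q_8}^{1/2}\lesssim1 .
\]
Let $G$ be the centered maximal function of $|\nabla u|1_{Q_4}$ with respect to $W\,dx\,dt$. Then $\langle G^q\rangle_{Q_1}\lesssim1$. For $X\in Q_1$ we have $|\nabla u(X)|\le G(X)$, and Lemma \ref{L:poin} gives
\begin{equation}\label{first}
|\cR_Xu(Y)|\lesssim G(X)\,d(X,Y),\qquad Y\in Q_1(X).
\end{equation}

Next let $\Theta$ be as in Theorem \ref{T:int}(c). We claim that
\begin{equation}\label{second}
|\cR_Xu(Y)|\lesssim(1+\Theta(X))\,d(X,Y)^2,\qquad Y\in Q_1(X).
\end{equation}
Only the points $Y=(y,\tau)$ with $\tau>t$ need an argument. Taking $Y=(x+e_i,t)$ in the definition of $\Theta$, we see that $|\nabla u(X)|\lesssim1+\Theta(X)$. Hence $|\cR_Xu|\lesssim1+\Theta(X)$ on $\overline{Q_1(X)}$. The function $\cR_Xu$ solves \eqref{Hu}, because affine functions of $x$ do. On the parabolic boundary of $Q_1(X)\cap\{\tau>t\}$ its absolute value is at most the supersolution
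\[
c\,(1+\Theta(X))\big(|y-x|^2+2n\lambda(\tau-t)\big).
\]
So \eqref{second} follows from the maximum principle.

By Theorem \ref{T:int}(c) and the comparison of $W$ with Lebesgue measure, there is $\eps_1=\eps_1(n,\lambda)>0$ such that $\langle(1+\Theta)^{\eps_1}\rangle_{Q_1}\lesssim1$. From \eqref{first} and \eqref{second},
\[
N\lesssim G+G^{1-\kappa}(1+\Theta)^\kappa .
\]
Since $q>2$, we can choose $\kappa\in(0,\alpha]$ so small that $2(1-\kappa)/q+2\kappa/\eps_1\le1$. H\"older's inequality completes the proof.
\end{proof}

The last lemma of this section concerns the coefficients. Let $m=m(z)$ be smooth, with $|m|\le\lambda W$. Define
\[
\beta(z,\rho)=\frac1{W(I_\rho(z))}\,\sup_f\Big|\int f\,m\,dz\Big|,
\]
where $f$ ranges over the functions with integral zero which are supported in $I_\rho(z)$ and $\rho^{-1}$-Lipschitz with respect to $d$. The following estimate is a version of results of Fefferman, Kenig and Pipher \cite{FKP} and Buckley \cite{Bu}.

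\begin{lemma}\label{L:beta}
For all $z_0$ and $r$,
\[
\int_0^r\int_{I_r(z_0)}\beta(z,\rho)^2\,W(z)\,dz\,\frac{d\rho}\rho\lesssim W(I_r(z_0)).
\]
\end{lemma}

\begin{proof}
Writing $m=(m+2\lambda W)-2\lambda W$, we reduce to the case $m\approx W$. Fix a dyadic grid. For a cube $P$ let $m_P=m(P)/|P|$, and let
\[
D_P=\sum_{P'}(m_{P'}-m_P)1_{P'},\qquad d_P=\|D_P\|_{L^1},
\]
where $P'$ runs over the children of $P$. Pinsker's inequality, for the probability vectors $m(P')/m(P)$ and $|P'|/|P|$, gives
\[
\frac{d_P^2}{m(P)}\le2\sum_{P'}m(P')\log\frac{m_{P'}}{m_P}.
\]
The right-hand side telescopes. By the reverse H\"older inequality,
\begin{equation}\label{ent}
\sum_{P\subset R_0}\frac{d_P^2}{m(P)}\le2\int_{R_0}m\log\frac m{m_{R_0}}\lesssim W(R_0).
\end{equation}

For a cube $R$ define $\beta(R)$ as above, with $R$ and $\ell(R)$ in place of $I_\rho(z)$ and $\rho$. If $f$ is admissible, then $\int fm=\sum_{P\subset R}\int fD_P$. Since $\int D_P=0$, we have $|\int fD_P|\le d_P\,\ell(P)/\ell(R)$. Also $\sum_{P\subset R}m(P)\,\ell(P)/\ell(R)=2m(R)$. By the Cauchy--Schwarz inequality,
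\[
\beta(R)^2W(R)\lesssim\sum_{P\subset R}\frac{\ell(P)}{\ell(R)}\,\frac{d_P^2}{m(P)}.
\]
Summing in $R$ and using \eqref{ent}, we obtain
\begin{equation}\label{dyad}
\sum_{R\subset R_0}\beta(R)^2W(R)\lesssim W(R_0).
\end{equation}

Now take a grid containing a cube of side $2^Jr$, and translate it by a vector chosen uniformly at random in that cube. Let $2^{-k-1}r<\rho\le2^{-k}r$. If $J=J(n)$ is large, then with probability at least $1/2$ the set $I_\rho(z)$ lies in a single cube $R$ of side $2^{J-k}r$, and in that event $\beta(z,\rho)\lesssim\beta(R)$. So the integral in the lemma is bounded by a constant times the expected value of $\sum\beta(R)^2W(R)$, the sum being over the cubes of side at most $2^Jr$ which meet $I_r(z_0)$. The lemma follows from \eqref{dyad} and doubling.
\end{proof}

\section{Proof of Theorem \ref{T:cme}}\label{S:cme}

\subsection{A bilinear estimate}

We work in the half-space of points $X=(z,s)=(x',t,s)$, $s>0$, in which $s$ is a space variable. Thus $\nabla=(\p_1,\dots,\p_{n-1},\p_s)$. Greek indices refer to any of these $n$ derivatives, and Latin ones to the first $n-1$. With $\kappa$ as in Lemma \ref{L:diff}, put
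\[
\cN F(X)=s|\nabla F(X)|+s^{1+\kappa}\sup_{0<d(X,Y)\le s/4}\frac{|\cR_XF(Y)|}{d(X,Y)^{1+\kappa}},
\]
\[
\|F\|^2=\int(\cN F)^2\,W\,dz\,\frac{ds}s .
\]

\begin{lemma}\label{L:bil}
Let $m=m(z)$ be smooth with $|m|\le\lambda W$. Let $R$ be a cube, and let $F$ be smooth with compact support in $R\times(0,\ell(R))$. Then for every $\alpha$,
\[
\Big|\int\p_\alpha F\;m\,dz\,ds\Big|\lesssim W(R)^{1/2}\|F\| .
\]
\end{lemma}

\begin{proof}
For $\p_\alpha=\p_s$ the integral vanishes, so let $\p_\alpha=\p_j$. Note that $\cN F$ is supported in $3R\times(0,2\ell(R))$. Fix a smooth $\phi\ge0$, supported in $I_{1/100}(0)$, even in each variable, with integral one. For a kernel $f$ write $f_\rho(z)=\rho^{-n-1}f(x'/\rho,t/\rho^2)$. Put $m^\rho=\phi_\rho*\phi_\rho*m$, and split $m=(m-m^s)+m^s$.

\emph{The part $m-m^s$.} We have $\rho\,\p_\rho\phi_\rho=-\big(\sum_{k<n}\p_k(x_k\phi)+\p_t(2t\phi)\big)_\rho$. Moving the derivatives to the second factor of the convolution, we get
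\[
m-m^s=-\int_0^s\p_\rho m^\rho\,d\rho=2\sum_{k=1}^n\int_0^s\eta^k_\rho*\xi^k_\rho*m\,\frac{d\rho}\rho .
\]
Here $(\eta^k,\xi^k)=(x_k\phi,\p_k\phi)$ for $k<n$, and $(\eta^n,\xi^n)=(2t\phi,\p_t\phi)$. All these kernels have integral zero. We drop the index $k$ and write $\check\eta(z)=\eta(-z)$. Then
\[
\int\p_jF(z,s)\,(\eta_\rho*\xi_\rho*m)(z)\,dz=\int\big(\p_j\check\eta_\rho*F(\cdot,s)\big)(z)\,(\xi_\rho*m)(z)\,dz .
\]
Convolution with $\p_j\check\eta_\rho$ annihilates affine functions of $x'$. Therefore, for every $z'\in I_{\rho/100}(z)$,
\[
\big|\big(\p_j\check\eta_\rho*F(\cdot,s)\big)(z)\big|\lesssim\frac1s\Big(\frac\rho s\Big)^\kappa\cN F(z',s).
\]
For the same $z'$, the definition of $\beta$ and doubling give
\[
|(\xi_\rho*m)(z)|\lesssim\beta(z',\rho)\,\rho^{-n-1}\,W(I_{\rho/100}(z)).
\]
We multiply these two bounds, average in $z'\in I_{\rho/100}(z)$ with respect to $W(z')\,dz'$, and integrate in $z$. It follows that
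\[
\Big|\int\p_jF\,(m-m^s)\,dz\,ds\Big|\lesssim\int\!\!\int\!\!\int_0^s\Big(\frac\rho s\Big)^\kappa\cN F(z',s)\,\beta(z',\rho)\,W(z')\,\frac{d\rho}\rho\,\frac{ds}s\,dz' .
\]
The integral of $(\rho/s)^\kappa1_{\{\rho<s\}}$ is $1/\kappa$, both against $d\rho/\rho$ and against $ds/s$. By the Cauchy--Schwarz inequality and Lemma \ref{L:beta}, the right-hand side is $\lesssim\|F\|\,W(R)^{1/2}$.

\emph{The part $m^s$.} Integrating by parts in $s$ and then in $x_j$,
\[
\int\p_jF\,m^s=-\int s\,\p_s(\p_jF\,m^s)=\int\big(\p_sF\cdot s\,\p_jm^s-\p_jF\cdot s\,\p_sm^s\big).
\]
Let $B$ denote $s\,\p_jm^s$ or $s\,\p_sm^s$. Both $B$ and $s\nabla B$ are convolutions of $m$ with smooth kernels of scale $s$ which have integral zero and are supported in $I_{s/50}(0)$.

Cover the half-space, with bounded overlap, by $d$-balls $U_i$ of radius $s_i/200$, where $s_i$ is the height of the center. Let $\{\chi_i\}$ be a subordinate partition of unity with $|\nabla\chi_i|\lesssim1/s_i$. For every $X=(z,s)\in U_i$,
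\[
\osc_{U_i}F\lesssim\cN F(X),\qquad\sup_{U_i}\big(|B|+s_i|\nabla B|\big)\lesssim\beta(z,s)\,s_i^{-n-1}\,W(I_s(z)).
\]
If $c_i$ is a value of $F$ in $U_i$, then $\int\chi_iB\,\p_\alpha F=-\int(F-c_i)\,\p_\alpha(\chi_iB)$. We insert the two bounds and average in $X\in U_i$ with respect to $W\,dz\,ds$. This gives
\[
\Big|\int\chi_iB\,\p_\alpha F\Big|\lesssim\int_{U_i}\cN F(z,s)\,\beta(z,s)\,W(z)\,dz\,\frac{ds}s .
\]
We sum in $i$, and conclude as before.
\end{proof}

\subsection{Flattening the boundary}

We use the change of variables of Dahlberg, Kenig, Stein and Ne\v cas, see \cite{KP}. Let $\varphi$ be an even mollifier on $\R^{n-1}$ with compact support, and put
\[
\Psi(x',s)=s+(\varphi_{\gamma s}*\psi)(x'),\qquad\Phi(z,s)=(x',\Psi(x',s),t).
\]
We fix $\gamma=\gamma(n,M)>0$ so small that $|\p_s\Psi-1|\le1/2$. Then $\Phi$ is a bi-Lipschitz diffeomorphism of $\{s>0\}$ onto $\{x_n>\psi(x')\}\times\R$. It preserves $z$, and hence $W$.

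For a cube $R$ of side $\ell$ and $j=0,1,2,3$ define the boxes
\[
\Pi_R^j=(j+1)R\times\big[\ell/(j+1),(j+2)\ell\big).
\]
As $R$ runs over a dyadic grid, the boxes $\Pi_R^0$ tile the half-space, and the boxes $\Pi^3_R$ have bounded overlap. Let
\[
b_R=\sup_{\Pi_R^3}\Big(|\p_s\Psi-1|+\sum_{k=2}^4\ell^{k-1}|\nabla^k\Psi|\Big).
\]
The functions $\p_s\Psi-1$ and $s^{k-1}\nabla^k\Psi$, $k\ge2$, are finite sums of convolutions of the bounded functions $\p_j\psi$ with smooth kernels of scale $s$, which have compact support and integral zero. Hence $b_R\lesssim1$, and Sobolev's inequality and Plancherel's theorem give the usual Carleson estimate $\sum_{R\subset P}b_R^2|R|\lesssim|P|$. By Lemma \ref{L:transfer},
\begin{equation}\label{bR}
\sum_{R\subset P}b_R^2\,W(R)\lesssim W(P)\qquad\text{for every cube }P.
\end{equation}

Let $u$ be as in Theorem \ref{T:cme}, and put $U=u\circ\Phi$ and $V=U^2$. All cubes below lie within distance $\lesssim r$ of $(x_0',t_0)$ and have side $\lesssim r$. If the constant $c$ in the theorem is large, then $u$ is a solution on the images of their boxes. Covering these images by boundedly many small $d$-balls, we obtain
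\begin{align}
\Big(\osc_{\Pi_R^j}U\Big)^2W(R)&\lesssim\int_{\Pi_R^{j+1}}s|\nabla U|^2\,W\,dz\,ds,\qquad j=1,2,\label{U1}\\
\int_{\Pi_R^0}(\cN U)^2\,W\,dz\,\frac{ds}s&\lesssim\Big(\osc_{\Pi_R^2}U\Big)^2W(R),\label{U2}\\
|U(X)-U(Y)|&\lesssim\big(d(X,Y)/\ell\big)^\kappa,\qquad X,Y\in\Pi_R^1 .\label{U3}
\end{align}
Here \eqref{U1} comes from Lemma \ref{L:poin}, and \eqref{U3} from Theorem \ref{T:int}(b). Estimate \eqref{U2} comes from Lemma \ref{L:diff}, since $|\nabla^2\Psi|\lesssim1/\ell$ gives
\[
|\cR_XU(Y)-\cR_{\Phi(X)}u(\Phi(Y))|\lesssim|\nabla u(\Phi(X))|\,d(X,Y)^2/\ell .
\]
For the points $Y$ with $d(X,Y)\gtrsim\ell$ one uses instead the bound $|\cR_XU(Y)|\lesssim\osc_{\Pi^1_R}U+\ell|\nabla U(X)|$.

For a smooth function $\chi$ put
\[
[\chi]_R=\sup_{\Pi_R^3}\big(\ell|\nabla\chi|+\ell^2|\nabla^2\chi|+\ell^2|\p_t\chi|\big).
\]
We have the identities
\begin{align*}
\cR_XV(Y)&=2U(X)\cR_XU(Y)+(U(Y)-U(X))^2,\\
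\cR_X(\chi V)(Y)&=\chi(X)\cR_XV(Y)+V(X)\cR_X\chi(Y)\\
&\qquad+(\chi(Y)-\chi(X))(V(Y)-V(X)).
\end{align*}
If $X=(z,s)\in\Pi_R^0$ and $d(X,Y)\le s/4$, then $Y\in\Pi_R^1$ and $|U(Y)-U(X)|\lesssim\cN U(X)\,d(X,Y)/\ell$. Together with \eqref{U3} and $|U|\le1$, this yields
\begin{equation}\label{prod}
\cN(\chi V)\lesssim|\chi|\,\cN U+[\chi]_R\qquad\text{in }\Pi_R^0 .
\end{equation}

\subsection{The energy estimate}

Fix a cube $R_0$ of side $\ell_0$, and let $0<\eps<\ell_0$. Let $\zeta=\zeta_1(z)\zeta_2(s)$ be a standard cutoff function, with $0\le\zeta\le1$, which equals $1$ on $3R_0\times[\eps,4\ell_0]$ and is supported in $4R_0\times[\eps/2,5\ell_0]$. Let $\cD$ be the family of cubes $R$ in the grid of $R_0$ such that $\Pi_R^3$ meets the support of $\zeta$. For $R\in\cD$ we have $[\zeta]_R\lesssim\ell(R)/\ell_0$, except for boundedly many generations with $\ell(R)\approx\eps$, for which $[\zeta]_R\lesssim1$. By \eqref{bR} and doubling,
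\begin{equation}\label{pack}
\sum_{R\in\cD}\big([\zeta]_R+b_R^2\big)W(R)\lesssim W(R_0).
\end{equation}
Our aim is to bound, uniformly in $\eps$, the finite quantity
\[
\cE=\int\zeta\,s\,|\nabla U|^2\,W\,dz\,ds .
\]
We call a term \emph{negligible} if its absolute value is $\lesssim W(R_0)+W(R_0)^{1/2}\cE^{1/2}$. Below, $m$ denotes any of the functions $a_{ij}W$. The letter $\theta$ denotes a function of $\nabla\Psi$ taken from a fixed finite list of functions which are smooth on $\{\p_s\Psi>0\}$. The letter $h$ denotes one of the functions $\p_s\Psi-1$ and $s\,\p_\alpha\p_\beta\Psi$.

\emph{Step 1. If $\chi=\zeta\theta$ or $\chi=\zeta\theta h$, then $\int\p_\alpha(\chi V)\,m$ is negligible.}

We have $|\chi|\lesssim\zeta$ and $[\chi]_R\lesssim[\zeta]_R+b_R$. Also $\sup_{\Pi_R^0}\zeta\le\inf_{\Pi_R^3}\zeta+c[\zeta]_R$. By \eqref{prod}, \eqref{U2} and \eqref{U1},
\begin{align*}
\|\chi V\|^2&\lesssim\sum_{R\in\cD}\Big(\sup_{\Pi_R^0}\zeta^2\,\Big(\osc_{\Pi_R^2}U\Big)^2+[\zeta]_R^2+b_R^2\Big)W(R)\\
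&\lesssim\sum_{R\in\cD}\int_{\Pi_R^3}\zeta^2s|\nabla U|^2W+\sum_{R\in\cD}\big([\zeta]_R^2+b_R^2\big)W(R)\lesssim\cE+W(R_0).
\end{align*}
Now apply Lemma \ref{L:bil} with the cube $6R_0$.

\emph{Step 2. The integral $\int\zeta\theta\,V\,\p_\alpha\p_\beta\Psi\;m$ is negligible.}

Every second derivative of $\Psi$ is a combination of terms $\p_\mu h$, because
\[
\p_\alpha\p_s\Psi=\p_\alpha(\p_s\Psi-1),\qquad\p_i\p_j\Psi=\p_s(s\,\p_i\p_j\Psi)-\p_i(s\,\p_j\p_s\Psi).
\]
We write
\[
\zeta\theta V\p_\mu h=\p_\mu(\zeta\theta hV)-hV\p_\mu(\zeta\theta)-\zeta\theta h\,\p_\mu V .
\]
The first term is covered by Step 1. The second contributes at most $c\sum_{\cD}b_R([\zeta]_R+b_R)W(R)\lesssim W(R_0)$. The third contributes at most
\[
c\int\zeta|h||\nabla U|W\lesssim\cE^{1/2}\Big(\sum_{R\in\cD}b_R^2W(R)\Big)^{1/2}\lesssim\cE^{1/2}W(R_0)^{1/2}.
\]

\emph{Step 3. The integral $\int\zeta\theta\,\p_\alpha V\;m$ is negligible.}

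Indeed, $\zeta\theta\,\p_\alpha V=\p_\alpha(\zeta\theta V)-\zeta V\p_\alpha\theta-\theta V\p_\alpha\zeta$. The first term is covered by Step 1, the second by Step 2 and the chain rule, and the third by \eqref{pack}.

\emph{Step 4. The quantity $\cE$ is negligible.}

We regard $s$ and $\zeta$ as functions of $(x,t)$ by means of $\Phi^{-1}$. Since $H(u^2)=2A\nabla u\cdot\nabla u$, \eqref{adj} with $g=s\zeta u^2$ gives
\[
\cE\approx2\int s\zeta\,A\nabla_xu\cdot\nabla_xu\;W\,dx\,dt=-\int\big(2A\nabla_x(u^2)\cdot\nabla_x(s\zeta)+u^2H(s\zeta)\big)W\,dx\,dt .
\]
The terms on the right in which a derivative falls on $\zeta$ are bounded by
\[
c\sum_{R\in\cD}[\zeta]_R\int_{\Pi_R^0}\big(1+s|\nabla U|\big)W\,dz\,\frac{ds}s\lesssim\sum_{R\in\cD}[\zeta]_RW(R)\lesssim W(R_0),
\]
where we used \eqref{U2} and \eqref{pack}. Since $s$ does not depend on $t$, what remains is
\[
-\sum_{i,j=1}^n\int\zeta\,\big(2\,\p_{x_i}(u^2)\,\p_{x_j}s+u^2\,\p_{x_i}\p_{x_j}s\big)\,a_{ij}W\,dx\,dt .
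\]
In the variables $(z,s)$ we have $dx\,dt=\p_s\Psi\,dz\,ds$, and
\[
\p_{x_n}=\frac1{\p_s\Psi}\,\p_s,\qquad\p_{x_j}=\p_j-\frac{\p_j\Psi}{\p_s\Psi}\,\p_s\quad(j<n).
\]
By \eqref{ind}, $a_{ij}W$ depends on $z$ only. So the last sum is a finite combination of the integrals of Steps 2 and 3.

\emph{Conclusion of the proof of Theorem \ref{T:cme}.} Step 4 gives $\cE\lesssim W(R_0)$. We let $\eps\to0$ and use \eqref{U1}, to obtain
\[
\sum_{R\subset R_0}\Big(\osc_{\Pi_R^1}U\Big)^2W(R)\lesssim W(R_0).
\]
This holds for all the cubes $R_0$ under consideration. By Lemma \ref{L:transfer} it remains true with Lebesgue measure in place of $W$.

Finally, let $(x,t)\in\Phi(\Pi_R^0)$. Then $\delta(x)\approx\ell(R)$. The connected set $C_{\delta(x)/2}(x,t)$ is covered by boundedly many sets $\Phi(\Pi_P^0)$, where $\ell(P)\approx\ell(R)$ and $P$ is within distance $\lesssim\ell(R)$ of $R$. So the oscillation of $u$ on it is at most the sum of the corresponding numbers $\osc_{\Pi_P^1}U$. Since $|\Phi(\Pi_R^0)|/\ell(R)\approx|R|$, the theorem follows by summing over $R$. \hfill$\Box$

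\section{Proof of Theorem \ref{T:par} and Theorem \ref{T:ell}}\label{S:main}

We return to the original matrix $A$. Near $X_0$ we identify $S_T$ with the space of the variables $z$, by means of the graph of $\psi$. Then $d\sigma\approx dz$.

\subsection{Proof of Theorem \ref{T:par}}

In this proof constants may also depend on $K$. Let $R_*\supset\Delta$ be a cube of side $\ell(R_*)\approx r$. For a dyadic subcube $R$ let $Y_R\in S_T$ be its center. Fix $\rho_R\approx\ell(R)$ such that $R\subset\Delta(Y_R,\rho_R)$, and put $Y_R^\pm=(Y_R)^\pm_{\rho_R}$. If the constant $c$ in the theorem is large, then Theorem \ref{T:FSY} and Lemma \ref{L:pole} apply at all these points and scales, with pole $X$ and with $2K$ in place of $K$. They show, together with the Harnack inequality, that $\omega=\omega^X$ is doubling and nonzero on $R_*$, and that
\begin{equation}\label{two}
\omega^{Y_R^+}(R)\ge c_1,\qquad\omega^{Y_R^+}(F)\le c_2\,\frac{\omega(F)}{\omega(R)}\quad\text{for Borel }F\subset R,
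\end{equation}
with constants $c_1,c_2>0$.

Fix a dyadic cube $R_0\subset R_*$. We first note that every solution in $\Om_T$ with $|u|\le1$ satisfies
\begin{equation}\label{disc}
\sum_{R\subset R_0}|u(Y_R^+)-u(Y_R^-)|^2\,|R|\lesssim|R_0| .
\end{equation}
Indeed, the segment joining $Y_R^-$ to $Y_R^+$ stays at distance $\approx\ell(R)$ from $S_T$. Cut it into boundedly many short pieces. Each piece lies in $C_{\delta(x)/2}(x,t)$ for all $(x,t)$ in a cylinder of radius $\approx\ell(R)$ around it. Hence the term of index $R$ is controlled by the integral in Theorem \ref{T:cme}, taken over these cylinders. They have bounded overlap as $R$ varies, so \eqref{disc} follows from that theorem.

Let $\Lambda>1$ and the integer $N\ge2$ be large, to be fixed below. Let $E\subset R_0$ be a Borel set with $\omega(E)<\Lambda^{-N}\omega(R_0)$. We will show that $|E|<|R_0|/2$. By outer regularity we may assume that $E$ is relatively open in $R_0$.

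For $k=1,\dots,N$ let $\cF_k$ be the family of maximal dyadic cubes $R\subset R_0$ such that $\omega(E\cap R)>\Lambda^{-k}\omega(R)$, and let $O_k$ be their union. Then $E\subset O_1\subset\dots\subset O_N$. Since $R_0\notin\cF_k$, maximality and doubling give
\[
\omega(E\cap R)\le c_3\Lambda^{-k}\omega(R),\qquad R\in\cF_k .
\]
We take $\Lambda>c_3$, so that the families $\cF_k$ are disjoint. Let $k\ge2$ and $R\in\cF_k$. The cubes of $\cF_{k-1}$ which meet $R$ are contained in $R$. Therefore
\[
\omega(O_{k-1}\cap R)\le\Lambda^{k-1}\omega(E\cap R)\le c_3\Lambda^{-1}\omega(R).
\]
Put $S_R=R\setminus O_{k-1}$ and $u_R(Z)=\omega^Z(S_R)$. We now fix $\Lambda$ so large that also $c_2c_3/\Lambda\le c_1/2$. By \eqref{two}, $u_R(Y_R^+)\ge c_1/2$. On the other hand $u_R(Y_R^-)=0$, because $Y_R^-$ is earlier than all the points of $R$.

The sets $S_R$, with $R\in\cF_k$ and $2\le k\le N$, are pairwise disjoint. So for any finite collection of these cubes, and any choice of signs, the solution $u=\sum\pm u_R$ satisfies $|u|\le1$. If the signs are independent and symmetric, then for each $R$ in the collection the expected value of $|u(Y_R^+)-u(Y_R^-)|^2$ is at least $|u_R(Y_R^+)-u_R(Y_R^-)|^2\ge c_1^2/4$. Taking expectations in \eqref{disc} and exhausting the families, we find
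\[
(N-1)\,|E|\le\sum_{k=2}^N\sum_{R\in\cF_k}|R|\lesssim|R_0| .
\]
Thus $|E|<|R_0|/2$, if $N$ is large enough.

We have shown that $|E|\ge|R_0|/2$ implies $\omega(E)\ge\Lambda^{-N}\omega(R_0)$, for every dyadic $R_0\subset R_*$. By Theorem \ref{T:CF}, \eqref{Ainf} and \eqref{RH} hold with $R_*$ in place of $\Delta$. Since $\Delta\subset R_*$, $\sigma(\Delta)\approx\sigma(R_*)$ and $\omega(\Delta)\approx\omega(R_*)$, they hold for $\Delta$. \hfill$\Box$

\subsection{Proof of Theorem \ref{T:ell}}

Let $\Delta'=\p\Om\cap B(y,\rho)$, with $y\in\p\Om$, $|y-x_0|\lesssim r$ and $\rho\lesssim r$. Let $E\subset\Delta'$ be a Borel set. Take $\tau$ and $T$ large, and put $J=(\tau-\rho^2,\tau+\rho^2)$ and $X=(y_\rho,\tau+c^2\rho^2)$, where $c$ is the constant of Theorem \ref{T:par} for $K=1$.

Solutions of $Lu=0$ are stationary solutions of \eqref{Hu}, and so $\omega_L^{y_\rho}(E)\ge\omega^X(E\times J)$. Moreover $\omega^X(\Delta'\times J)\gtrsim1$, by Theorem \ref{T:FSY}(a) and the Harnack inequality. Theorem \ref{T:par} now gives $\omega_L^{y_\rho}(E)\gtrsim(\sigma(E)/\sigma(\Delta'))^c$. By the second part of Lemma \ref{L:pole},
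\[
\frac{\omega_L^x(E)}{\omega_L^x(\Delta')}\gtrsim\Big(\frac{\sigma(E)}{\sigma(\Delta')}\Big)^c,\qquad x\in\Om\setminus B(y,2\rho).
\]
This inequality contains both the doubling property and condition (i) of Theorem \ref{T:CF}, for the Euclidean cubes of $\R^{n-1}$ near $x_0'$. The conclusion follows as in the previous proof. \hfill$\Box$

\subsection{Proof of Corollary \ref{C:meas}}

Suppose that $\omega_j^X\to\omega$ weakly along a subsequence. After doubling the constant $c$, we may apply \eqref{RH} on $2\Delta=\Delta(X_0,2r)$. It shows that the densities $d\omega_j^X/d\sigma$ are bounded in $L^p(2\Delta)$. They therefore converge weakly in $L^p(2\Delta)$, and their limit is the density of $\omega$ on $2\Delta$. In particular $\omega_j^X(E)\to\omega(E)$ for every Borel set $E\subset\Delta$. The numbers $\omega^X_j(\Delta)$ are bounded from below, by Theorem \ref{T:FSY}(a) and the Harnack inequality. Hence \eqref{Ainf} passes to the limit, and so does \eqref{RH}, by weak lower semicontinuity of the norm. The elliptic case is identical. \hfill$\Box$

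\end{document}
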